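\documentclass{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{claim}{Claim}

\newcommand{\lgO}{\tilde O}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\recin}{\mathsf{in}}
\newcommand{\recout}{\mathsf{out}}
\newcommand{\recstart}{\mathsf{start}}

\begin{document}
\title{Succinct Oracles for\\Exact Distances in Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An unweighted planar graph on $n$ nodes can be stored in $O(n)$ bits. We ask how much more must be stored in order to answer distance queries quickly.
The known exact oracles with polylogarithmic query time occupy at least $n^{1+o(1)}$ words, and those that fit into $O(n)$ words need time about $\sqrt n$ per query.

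We show that, for undirected graphs, a vanishing amount of extra space is enough.
\begin{itemize}
\item Every unweighted planar graph has an exact distance oracle with polylogarithmic query time that occupies $O(n)$ {\em bits}. Its size exceeds the information-theoretic minimum by only $o(n)$ bits.
\item For integer edge weights of average at most $W$ and for any $t\geq1$, an index of $O(n/t)$ bits, kept next to the adjacency lists, gives exact distances in time $(tW\log n)^{O(1)}$. A polynomial dependency on $t$ is necessary.
\item The distances among any $k$ nodes of an unweighted planar graph can be stored in $\lgO(k^cn^{1-c})$ bits, for an absolute constant $c>0$, and retrieved in polylogarithmic time without access to the graph.
\end{itemize}
(Throughout, $\lgO(\cdot)$ hides factors polylogarithmic in the size of the graph.)
\end{abstract}

\section{Introduction}

A {\em distance oracle} is a data structure that reports the distance between any two nodes of a graph. One would like it to be no larger than the graph, almost as fast as a table look-up, and exact. For planar graphs, two lines of work have approached this goal.

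The first gives up exactness. Thorup~\cite{Tho04} and Klein~\cite{Kle02} obtained stretch $1+\epsilon$ with $O(n\epsilon^{-1}\log n)$ words and query time $O(\epsilon^{-1})$. Kawarabayashi, Klein, and Sommer~\cite{KKS11} reached linear space with polylogarithmic query time. Sommer~\cite{Som11} (see also~\cite{KST13}) improved the product of space and query time. His strongest result concerns {\em moderate} weights, whose average is polylogarithmic in $n$, a setting that he motivated by road networks. He posed the goal of linear space with almost constant query time, which Le and Wulff-Nilsen~\cite{LW21} attained for fixed $\epsilon$; see also~\cite{CCL23,Le23}.

The second line keeps exactness and gives up linear space. Starting with~\cite{CDW17,GMWW18}, and building on Cabello's use of Voronoi diagrams~\cite{Cab19}, it has led to oracles with $n^{1+o(1)}$ words and polylogarithmic query time, or with $n\log^{2+o(1)}n$ words and query time $n^{o(1)}$~\cite{LP21,CGL23}. Oracles of the first kind can now be built in almost linear time~\cite{MP26}. Within $O(n)$ words, however, the best query time has remained $O(n^{1/2+\delta})$ since the work of Mozes and Sommer~\cite{MS12} and Nussbaum~\cite{Nus11}. Table~\ref{tab:results} lists these bounds.

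For an unweighted graph, even $O(n)$ words is a logarithmic factor more than the input. Such a graph can be encoded in $O(n)$ bits~\cite{Tur84}, and there are {\em succinct} encodings, of length optimal up to lower-order terms, that support adjacency and neighborhood queries~\cite{BF10}. Compact encodings that also support distance queries are known for more restricted classes, such as graphs of bounded treewidth~\cite{FK14}.

\begin{table}[h]
\begin{center}
\begin{tabular}{|l|l|l|l|l|}
\hline
Space & Query & Stretch & Weights & Reference\\
\hline\hline
$O(n\log n)$ words & $O(1)$ & $1+\epsilon$ & any & \cite{Tho04,Kle02}\\
$O(n\log\log n\log^*n)$ words & $O(\log\log\log n)$ & $1+\epsilon$ & moderate & \cite{Som11}\\
$O(n)$ words & $O(1)$ & $1+\epsilon$ & any & \cite{LW21}\\
\hline
$O(n^{3/2+\delta})$ words & $O(1)$ & $1$ & unit & \cite{FMW21,FMW26}\\
$n^{1+o(1)}$ words & $\log^{2+o(1)}n$ & $1$ & any & \cite{LP21,CGL23}\\
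$n\log^{2+o(1)}n$ words & $n^{o(1)}$ & $1$ & any & \cite{LP21,CGL23}\\
$O(n)$ words & $O(n^{1/2+\delta})$ & $1$ & any & \cite{MS12,Nus11}\\
\hline\hline
optimum $+\ o(n)$ bits & $\log^{O(1)}n$ & $1$ & unit & Theorem~\ref{thm:succinct}\\
the graph $+\ o(n)$ bits & $\log^{O(1)}n$ & $1$ & moderate, integer & Theorem~\ref{thm:index}\\
\hline
\end{tabular}
\end{center}
\caption{Distance oracles for undirected planar graphs, for fixed $\epsilon,\delta>0$. The earlier exact oracles for arbitrary weights also handle digraphs.\label{tab:results}}
\end{table}

We prove that exact distances and polylogarithmic query time are compatible with optimal space. All graphs in this paper are simple and undirected. We use the word RAM with words of $\Theta(\log n)$ bits, and all our data structures can be built deterministically in polynomial time. Let $B(n)=\Theta(n)$ be the binary logarithm of the number of non-isomorphic planar graphs on $n$ nodes. Distances determine the graph, so an exact oracle needs $B(n)-O(1)$ bits in the worst case.

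\begin{theorem}\label{thm:succinct}
Every unweighted planar graph on $n$ nodes has an exact distance oracle that occupies $B(n)+o(n)$ bits and has query time $\log^{O(1)}n$.
\end{theorem}

As in any encoding of this size, the node names $1,\dots,n$ are chosen by the encoder. The theorem follows from a stronger statement, which allows arbitrary node names and any representation of the graph that lists the edges at a node in constant time per edge.

\begin{theorem}\label{thm:index}
Let $G$ be a planar graph on $n$ nodes with positive integer edge weights of average at most $W$, and let $t\geq1$. There is an index of $O(n/t)$ bits that, together with read access to the adjacency lists of $G$, answers exact distance queries in time $(tW\log n)^{O(1)}$.
\end{theorem}

For moderate integer weights this gives linear space and polylogarithmic query time. The tradeoff in $t$ is optimal up to the value of the exponent (Proposition~\ref{prop:lower}).

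Both theorems rest on an oracle for a subset of the nodes, called {\em terminals}. Abboud, Gawrychowski, Mozes, and Weimann~\cite{AGMW18} showed that the distances among $k$ terminals can be compressed into $\lgO(\sqrt{kn})$ bits, and there is an emulator of about the same size~\cite{CGMW18}. Neither comes with polylogarithmic query time. Compression with fast queries is known for distances to the nodes of one face~\cite{LP19,MWW22}. We obtain it for arbitrary terminals.

\begin{theorem}\label{thm:terminals}
There is a constant $c>0$ such that, for every unweighted planar graph on $n$ nodes and every set of $k\geq1$ terminals, there is a data structure of $\lgO(k^cn^{1-c})$ bits that reports the exact distance between any two terminals in time $\log^{O(1)}n$. Queries do not access the graph.
\end{theorem}

The results are asymptotic, and we have kept the proofs simple at the expense of the exponents. We get $c=1/578$, and the exponents in the query times are large.

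\paragraph{Techniques}
As in~\cite{Tho04,Kle02}, we separate the graph by shortest paths. A query then asks for $\min_i(p_u(i)+p_v(i))$, where the {\em profile} $p_u$ lists the distances from $u$ to the portals on one path. There are two ways to assemble a profile from shifted segments of other profiles. If a small separator surrounds $u$, few segments of the profiles of the separator nodes suffice. If another node is close to $u$, few segments of its profile suffice; this is the unit-Monge property used in~\cite{AGMW18,MWW22}. The first step alone takes at least linear space on a grid, and the second does so on a path. Our main idea is to alternate them, using separators that are both small and covered by few small balls. This describes the profiles of all terminals in sublinear space with only $O(\log\log n)$ levels of indirection.

To find the minimum, we adapt the Voronoi point location of Gawrychowski, Mozes, Weimann, and Wulff-Nilsen~\cite{GMWW18}. In our version, a whole segment acts as one site, ties between shortest paths are allowed, and all tests are made on profiles, so no shortest-path trees are stored. As in the oracle of Long and Pettie~\cite{LP21}, each level leaves a constant number of candidates. A query therefore explores $3^{O(\log\log n)}$ branches.

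\section{Preliminaries}

We write $d_H$ for distance in a graph $H$, and $[b]$ for $\{1,\dots,b\}$. A {\em cyclic interval} of $[b]$ is an interval, possibly empty, or the complement of an interval. Graphs are unweighted except in the proof of Theorem~\ref{thm:index}.

\subsection{Planar Separators and $r$--divisions}

\begin{lemma}[{Lipton and Tarjan~\cite{LT79}; Thorup~\cite[Lemma~2.3]{Tho04}}]\label{lem:separator}
In a connected planar graph one can find, in polynomial time, three shortest paths such that each component left after deleting their nodes has at most half of the nodes.
\end{lemma}

Let $H^+$ be a plane triangulation. A {\em region} is a connected subgraph of $H^+$. A {\em hole} of a region is a face of the region that is not a face of $H^+$. If a node of a region lies on none of its holes, then the region contains all triangles of $H^+$ around that node. We use the recursive form of Frederickson's $r$--divisions~\cite{Fre87}.

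\begin{lemma}[Klein, Mozes, and Sommer~\cite{KMS13}]\label{lem:division}
Let $H^+$ be a plane triangulation on $m$ nodes. Let $r_0,\dots,r_h$ satisfy $r_{j+1}\geq2r_j$ and $r_{h-1}<m\leq r_h$, where $r_0$ exceeds a suitable constant. One can compute in polynomial time a tree of regions with levels $0,\dots,h$, whose root on level $h$ is $H^+$, such that:
\begin{itemize}
\item each level $j<h$ has $O(m/r_j)$ regions;
\item a region on level $j$ has $O(r_j)$ nodes and $O(1)$ holes, and $O(\sqrt{r_j})$ of its nodes lie on holes;
\item a node shared by two regions of the same level lies on a hole of both;
\item a region on level $j\geq1$ is the union of its $O(r_j/r_{j-1})$ children.
\end{itemize}
\end{lemma}

Apply the lemma with $h=1$ and $r_0=r<n$ to a triangulation of a planar graph $G$ on $n$ nodes. The nodes on holes form a set $Z$ of size $O(n/\sqrt r)$, and each component of $G-Z$ is incident to $O(r)$ edges of $G$.

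\subsection{Succinct Encodings}

\begin{lemma}[Blelloch and Farzan~\cite{BF10}]\label{lem:encoding}
After a suitable naming of its nodes, a planar graph on $n$ nodes can be stored in $B(n)+o(n)$ bits so that the neighbors of any node can be listed in constant time per neighbor.
\end{lemma}

\subsection{Distances to a Face}

A {\em facial instance} $(H;x_1,\dots,x_b)$ consists of a connected plane graph $H$ and distinct nodes $x_1,\dots,x_b$, called {\em portals}. The portals must occur in this order on a simple path that is a contiguous part of the boundary walk of a face. They need not be adjacent. The {\em profile} of a node $u$ is the function $p_u(i)=d_H(u,x_i)$ on $[b]$. The following facts are standard.

\begin{lemma}\label{lem:monge}
Let $u,v$ be nodes of a facial instance, and let $\Delta=p_u-p_v$.
\begin{enumerate}
\item[(a)] If a shortest $u$--$x_i$ path meets a shortest $v$--$x_j$ path, then $\Delta(j)\leq\Delta(i)$.
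\item[(b)] For every number $\theta$, the set $\{i:\Delta(i)<\theta\}$ is a cyclic interval.
\item[(c)] The set $[b]$ splits into at most $4d_H(u,v)+1$ intervals on which $\Delta$ is constant.
\item[(d)] Let $D\subseteq[b]$ be a union of $a$ intervals, and let $Y$ be a set of nodes that meets a shortest $u$--$x_i$ path for every $i\in D$. Then $D$ splits into at most $a+2\abs Y$ intervals, on each of which $p_u-p_y$ is constant for some $y\in Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Exchanging the two paths at a common node gives $p_u(j)+p_v(i)\leq p_u(i)+p_v(j)$.

(b) Otherwise there are indices $i,j,i',j'$ in this cyclic order with $\Delta(i),\Delta(i')<\theta\leq\Delta(j),\Delta(j')$. Join $x_i$ and $x_{i'}$ to $u$, and join $x_j$ and $x_{j'}$ to $v$, by shortest paths. The four portals alternate around a face, so a path of the first pair meets a path of the second pair. This contradicts (a).

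(c) The values of $\Delta$ are integers of absolute value at most $d_H(u,v)$. Hence at most $2d_H(u,v)$ half-integer thresholds are crossed, and by (b) each is crossed at most twice.

(d) For every $i\in[b]$, choose $y\in Y$ minimizing $d_H(u,y)+p_y(i)$, and break ties by a fixed order on $Y$. For $i\in D$ the minimum equals $p_u(i)$. By (b), the sequence of choices has no subsequence $y,y',y,y'$ with $y\neq y'$. Its runs thus form a Davenport--Schinzel sequence of order two, so there are at most $2\abs Y-1$ of them~\cite{SA95}. Intersect the runs with $D$.
\end{proof}

\section{A Compact Description of the Distances to a Face}
\label{sec:description}

Fix a facial instance $(H;x_1,\dots,x_b)$ on $m$ nodes. A {\em description} is a collection of {\em records}. A record $\alpha$ is owned by a node of $H$, whose profile we denote by $p_\alpha$. The record partitions $[b]$ into intervals, called {\em segments}. Each segment is of one of three kinds:
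\begin{itemize}
\item {\em explicit}, which is allowed only if it consists of one index;
\item {\em linked} to another record $\beta$, which is allowed only if $p_\alpha-p_\beta$ is constant on it;
\item {\em blank}.
\end{itemize}
Links must not form cycles. A record {\em resolves} an index $i$ if its segment containing $i$ is explicit or is linked to a record that resolves $i$. A description {\em covers} a set $U$ of nodes if each $u\in U$ owns a record that resolves all of $[b]$. Its {\em size} is the total number of segments, and its {\em depth} is the largest number of records in a chain of links.

\begin{proposition}\label{prop:description}
For every set $U$ of $k$ nodes and every $t\geq2$, one can compute a description that covers $U$ and has size $O(m/t+(k+b)t^{16})$ and depth $O(\log\log m)$.
\end{proposition}

\subsection{Boundaries Covered by Few Balls}

Triangulating $H$ arbitrarily could join nodes that are very far apart in $H$. We fill the faces in a way that limits this effect.

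\begin{lemma}\label{lem:fill}
A connected plane graph $H$ on $m\geq3$ nodes is a subgraph of a plane triangulation $H^+$ on $O(m)$ nodes such that $d_H(u,v)=O(d_{H^+}(u,v)^3)$ for all $u,v\in V(H)$.
\end{lemma}
\begin{proof}
Let $s_j$ be the largest power of two that is at most $j^2$. Consider a face with boundary walk $w_0,\dots,w_{\ell-1}$; note that $\ell\geq3$. Let $J\geq1$ be the largest integer with $2s_J<\ell$. Draw nested cycles $C_1,\dots,C_J$ inside the face. The cycle $C_j$ has a new node $(j,i)$ for each multiple $i$ of $s_j$ in $\{0,\dots,\ell-1\}$. This node has {\em height} $j$ and {\em anchor} $w_i$. Nodes of $H$ have height $0$ and are their own anchors. Join $(1,i)$ to $w_i$, and join $(j,i)$ to $(j-1,i)$ for $j\geq2$.

The cycle $C_j$ has at least $3$ and at most $4\ell/j^2$ nodes. Treating every face in this way therefore gives a simple plane graph on $O(m)$ nodes. Add edges until it is a triangulation $H^+$.

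Before these last edges are added, a face between heights $j$ and $j+1$ has its anchors within distance $s_{j+1}$ of each other in $H$. The face inside $C_J$ has its anchors within distance $\ell\leq2s_{J+1}$. Thus a step along an edge of $H^+$ from a node of height $j$ changes the height by at most one and moves the anchor by at most $2(j+1)^2$. A walk of $s$ steps that starts in $H$ stays at height at most $s$, so it moves the anchor by $O(s^3)$.
\end{proof}

We now prove Proposition~\ref{prop:description}. We may assume that $m$ and $t$ exceed a large constant. Set
\[
r_0=t^{16},\qquad r_{j+1}=r_j^{17/16},
\]
and let $h$ be the first index with $r_h\geq\abs{V(H^+)}$. Then $h=O(\log\log m)$. If $h=0$, we give each $u\in U$ a record with $b\leq r_0$ explicit segments, and we are done. Otherwise we apply Lemma~\ref{lem:division} to $H^+$.

For a region $P$, let $\partial P$ be the set of nodes of $H$ on the holes of $P$, and let $I(P)=\{i:x_i\in V(P)\}$.

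\begin{claim}\label{claim:regions}
Let $P$ be a region on level $j<h$.
\begin{enumerate}
\item[(a)] A path in $H$ from a node of $P$ to a node outside $V(P)\setminus\partial P$ meets $\partial P$.
\item[(b)] If $P'$ is a child of $P$ or a region on level $j$, then no node of $\partial P$ lies in $V(P')\setminus\partial P'$.
\item[(c)] The set $I(P)$ is a union of $O(\sqrt{r_j})$ intervals.
\item[(d)] There is a set $N(P)\subseteq\partial P$ of size $O(r_j^{3/8})$ such that every node of $\partial P$ is within distance $O(r_j^{3/8})$ of $N(P)$ in $H$.
\end{enumerate}
\end{claim}
\begin{proof}
A node of $H$ in $V(P)\setminus\partial P$ has all its neighbors in $P$, which gives (a).

For (b), a node of $\partial P$ that belongs to another region on level $j$ lies on a hole of that region, by Lemma~\ref{lem:division}. If a node of a child $P'$ lies on no hole of $P'$, then all its triangles belong to $P'$ and hence to $P$, so it lies on no hole of $P$.

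For (c), consider the simple path that carries the portals. By (a), each of its maximal subpaths with all nodes in $P$ ends at a node of $\partial P$ or at the end of the path.

For (d), the boundary of a hole is a connected subgraph of $H^+$ on $O(\sqrt{r_j})$ nodes. Visit its nodes by a walk of length $O(\sqrt{r_j})$ around a spanning tree, and cut the walk into stretches of $\lceil r_j^{1/8}\rceil$ steps, the last one possibly shorter. From each stretch that contains a node of $H$, put one such node into $N(P)$. There are $O(1)$ holes, so $\abs{N(P)}=O(r_j^{3/8})$. The distance bound follows from Lemma~\ref{lem:fill}.
\end{proof}

\subsection{Preprocessing Algorithm}

Each region $P$ below the root has records $\recin(P,y)$ and $\recout(P,y)$, owned by $y$, for every $y\in\partial P$. It also has records $\recin^*(P,z)$ and $\recout^*(P,z)$, owned by $z$, for every $z\in N(P)$. The $\recin$-records are responsible for the portals in $P$, and the $\recout$-records for all portals. Each $u\in U$ owns one more record, $\recstart(u)$.

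In a record owned by $z$, to {\em route} a set $D$ through $\recin(P,\cdot)$ means the following. Split $D$ by Lemma~\ref{lem:monge}(d), applied to $z$ and $Y=\partial P$, and link each interval to $\recin(P,y)$ for its node $y$. Routing through $\recout(P,\cdot)$ is defined in the same way.

\begin{tabbing}
\qquad\=\qquad\=\qquad\=\kill
{\bf describe} $(H,U)$\\
{\sc For Each} region $P$ on a level $j<h$, with parent $R$\\
\>{\sc For Each} $y\in\partial P$\\
\>\>let $z\in N(P)$ be nearest to $y$, and split $[b]$ into maximal intervals on which $p_y-p_z$ is constant\\
\>\>$\recin(P,y)$: link these intervals to $\recin^*(P,z)$\\
\>\>$\recout(P,y)$: link these intervals to $\recout^*(P,z)$\\
\>{\sc For Each} $z\in N(P)$\\
\>\>$\recin^*(P,z)$: if $j=0$, make every index of $I(P)$ explicit;\\
\>\>\>otherwise route $I(P')$ through $\recin(P',\cdot)$ for every child $P'$ of $P$\\
\>\>$\recout^*(P,z)$: route $I(P')$ through $\recin(P',\cdot)$ for every child $P'$ of $R$;\\
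\>\>\>if $R$ is not the root, also route $[b]\setminus I(R)$ through $\recout(R,\cdot)$\\
{\sc For Each} $u\in U$, choose a region $P$ on level $0$ that contains $u$\\
\>$\recstart(u)$: make every index of $I(P)$ explicit, and route $[b]\setminus I(P)$ through $\recout(P,\cdot)$
\end{tabbing}

The intervals created for one record may overlap. We sort them by their left ends and remove from each the prefix covered by earlier ones. The maximal uncovered intervals become blank segments. A record with $a$ intervals thus has at most $2a+1$ segments.

\paragraph{Correctness and depth}
Every use of Lemma~\ref{lem:monge}(d) is justified by Claim~\ref{claim:regions}(a) and (b). For a region $P$ above level $0$, the set $I(P)$ is the union of the sets $I(P')$ of its children. By induction from level $0$ upwards, $\recin^*(P,z)$ and $\recin(P,y)$ resolve all of $I(P)$. The root $R$ has $I(R)=[b]$. By induction from level $h-1$ downwards, $\recout^*(P,z)$ and $\recout(P,y)$ resolve all of $[b]$. Hence so does $\recstart(u)$.

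A chain of links climbs through $\recout$-records and then descends through $\recin$-records, and it uses two records per level in each direction. The depth is therefore at most $4h+1$.

\paragraph{Space requirements}
Level $j$ has $O(m/r_j)$ regions. By Lemma~\ref{lem:monge}(c), (d) and Claim~\ref{claim:regions}(c), (d), we have the following bounds, up to constant factors.
\begin{center}
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|l|l|l|l|}
\hline
Record & Number per region & Segments per record & Total on level $j$\\
\hline
$\recin$, $\recout$ & $r_j^{1/2}$ & $r_j^{3/8}$ & $m\,r_j^{-1/8}$\\
$\recout^*$ & $r_j^{3/8}$ & $r_{j+1}\,r_j^{-1/2}$ & $m\,r_j^{-1/16}$\\
$\recin^*$, $j\geq1$ & $r_j^{3/8}$ & $r_j\,r_{j-1}^{-1/2}$ & $m\,r_{j-1}^{-13/128}$\\
\hline
\end{tabular}
\end{center}
These totals decrease at least geometrically, so their sum is $O(m\,r_0^{-1/16})=O(m/t)$.

On level $0$ we have $\sum_P\abs{I(P)}\leq b+\sum_P\abs{\partial P}=O(b+m/\sqrt{r_0})$. The $\recin^*$-records of this level thus have $O(b\,r_0^{3/8}+m\,r_0^{-1/8})$ segments. Finally, each record $\recstart(u)$ has $O(r_0)$ segments. The size is $O(m/t+(k+b)t^{16})$, which proves Proposition~\ref{prop:description}.\qed

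\subsection{Query Algorithm}

We need to evaluate profiles and to compare them. The difference of two profiles may be constant on long intervals, and we skip these with fingerprints, in the spirit of Karp and Rabin~\cite{KR87}.

\begin{lemma}\label{lem:access}
A description of size $S$ and depth $O(\log\log m)$ that covers $U$ can be stored in $O(S)$ words so that, for $u,v\in U$, the following can be computed in time $\log^{O(1)}m$:
\begin{enumerate}
\item[(i)] the value $p_u(i)$, for a given index $i$;
\item[(ii)] the cyclic interval $\{i:p_u(i)-p_v(i)<\theta\}$, for a given integer $\theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
For integers $\chi(1),\dots,\chi(b-1)$, define
\[
\Phi_u(i)=\sum_{l<i}\chi(l)\,\bigl(p_u(l+1)-p_u(l)\bigr).
\]
If $p_u-p_v$ is constant on $[i,j]$, then so is $\Phi_u-\Phi_v$. We choose $\chi$ so that, otherwise, $\Phi_u-\Phi_v$ takes different values at $i$ and $j$. This asks that at most $m^4$ nonzero linear forms in $\chi$ do not vanish. Choose $\chi(1),\chi(2),\dots$ in order. Each form excludes at most one value of the last variable that occurs in it, so values in $[m^4+1]$ suffice.

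Each record is stored as a sorted array of segments. An explicit segment holds the values of $p$ and $\Phi$. A linked segment holds a pointer and the two constant differences. Following links and adding the constants gives $p_u(i)$ and $\Phi_u(i)$. This proves (i).

For (ii), let $\Delta=p_u-p_v$. We can now test whether $\Delta$ is constant on an interval. By binary search we can therefore find the next change of $\Delta$ from any index, in either cyclic direction. If $\Delta$ is constant, we are done. Otherwise we find two neighboring indices with different values. Rotate and, if necessary, reflect the numbering so that they become $1$ and $b$, with $\Delta(1)>\Delta(b)$.

By Lemma~\ref{lem:monge}(b), the set $\{i:\Delta(i)>\Delta(b)\}$ is a prefix $[1,a]$, which we find by binary search. The sublevel sets with threshold at most $\Delta(b)$ avoid index $1$, so they are ordinary intervals. Hence, on $[a+1,b]$, the function $\Delta$ is first nonincreasing and then nondecreasing. Similarly, the superlevel sets with threshold above $\Delta(b)$ avoid index $b$, so on $[1,a]$ it is first nondecreasing and then nonincreasing. We find the two turning points by binary search on the sign of the next change. This splits $[b]$ into at most four monotone parts, and one more binary search in each part yields the answer.
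\end{proof}

\section{Exact Distance Oracle}

\subsection{Overview}

Section~\ref{sec:description} gives access to single entries of a profile. A distance query needs the minimum of the sum of two profiles. The following theorem, proved in Section~\ref{sec:minsum}, provides it.

\begin{theorem}[Min-Sum Oracle]\label{thm:minsum}
Let $(H;x_1,\dots,x_b)$ and $(H';x'_1,\dots,x'_b)$ be facial instances on at most $m$ nodes each, with profiles $p$ and $p'$. Let $U\subseteq V(H)$ and $U'\subseteq V(H')$ have size at most $k$, and let $t\geq2$. There is a data structure of size $\lgO(m/t+(k+b)t^{288})$ that, given $u\in U$ and $v\in U'$, returns
\[
\min_{i\in[b]}\bigl(p_u(i)+p'_v(i)\bigr)
\]
in time $\log^{O(1)}m$. The query time does not depend on $t$.
\end{theorem}

A separator path may contain a constant fraction of all nodes, so we cannot make each of its nodes a portal. Fewer portals suffice, even for exact distances.

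\begin{lemma}\label{lem:portals}
Let $K$ be a connected graph with $m$ nodes and $k$ terminals, let $Q$ be a shortest path in $K$, and let $\lambda\geq1$ be an integer. There is a set $X\subseteq V(Q)$ of size $O(k\sqrt\lambda+m/\sqrt\lambda)$ with the following property. If some shortest path between two terminals meets $Q$, then some shortest path between them meets $X$.
\end{lemma}
\begin{proof}
Let the {\em layer} of a node be its distance from the first node of $Q$. Choose a residue $a$ such that at most $m/\lambda$ nodes have a layer congruent to $a$ modulo $\lambda$. {\em Mark} these nodes and all terminals. A {\em band} consists of the nodes with layers in $[a+j\lambda,a+(j+1)\lambda]$, for an integer $j$. Each node lies in at most two bands, and each band contains at most $\lambda+1$ nodes of $Q$.

Consider a band and two marked nodes $y,y'$ in it, possibly equal. If a node of $Q$ in this band lies on a shortest $y$--$y'$ path of $K$, add one such node to $X$. A band with $\mu$ marked nodes contributes at most $\min\{\lambda+1,\mu^2\}\leq\mu\sqrt{\lambda+1}$ nodes. Summing over the bands gives the size bound.

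Now let a shortest path between terminals pass through $q\in V(Q)$. If $q$ is marked, then the pair $y=y'=q$ puts $q$ into $X$. Otherwise, let $y$ be the last marked node before $q$ on the path, and let $y'$ be the first one after $q$. An edge changes the layer by at most one, so the subpath from $y$ to $y'$ lies in one band. We can therefore replace it by a shortest $y$--$y'$ path through $X$.
\end{proof}

\subsection{High-level Construction: Preprocessing and Query Algorithms}

\begin{proof}[Proof of Theorem~\ref{thm:terminals}]
Let $t\geq2$ be an integer, to be fixed below.

\paragraph{Preprocessing Algorithm}
Start with the components of the graph. In a component $K$, find the three paths of Lemma~\ref{lem:separator}, delete their nodes, and recurse on the resulting components. Discard components without terminals. The recursion has depth $O(\log n)$, and the components at each depth are disjoint.

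Consider a component $K$ with $m_K$ nodes and $k_K$ terminals, and one of its three paths $Q$. Choose $X$ by Lemma~\ref{lem:portals} with $\lambda=t^{578}$, and skip $Q$ if $X$ is empty. Number the nodes of $X$ as $x_1,\dots,x_b$ along $Q$. Then $b=O(k_Kt^{289}+m_K/t^{289})$.

Cut the embedding of $K$ open along $Q$. That is, duplicate the edges and the inner nodes of $Q$, and attach every other edge at an inner node to the copy on its own side. This gives a connected plane graph $\hat K$ on at most $2m_K$ nodes, in which two copies $Q^1,Q^2$ of $Q$ bound a new face. If $Q$ has at most one edge, let $\hat K=K$ and $Q^1=Q^2=Q$. For $\sigma\in\{1,2\}$, the copies of $x_1,\dots,x_b$ on $Q^\sigma$ define a facial instance on $\hat K$, with profiles $p^\sigma$. Represent each terminal by one of its copies. For every terminal $u$ of $K$,
\begin{equation}\label{eq:cut}
d_K(u,x_i)=\min\{p^1_u(i),p^2_u(i)\}.
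\end{equation}
Indeed, every path in $\hat K$ projects to a walk of the same length in $K$. Conversely, since $Q$ is a shortest path, some shortest $u$--$x_i$ path follows $Q$ from the moment it first meets $Q$. This path lifts to $\hat K$.

For each of the four pairs $(\sigma,\tau)$, build the oracle of Theorem~\ref{thm:minsum} for the profiles $p^\sigma$ and $p^\tau$ and the terminals of $K$. Each terminal stores the list of the $O(\log n)$ components that contain it, with pointers to its entries in their oracles.

The oracles of $K$ have size $\lgO(m_K/t+k_Kt^{577})$, so the total size is $\lgO(n/t+kt^{577})$. Taking $t=1+\lceil(n/k)^{1/578}\rceil$ gives $\lgO(k^cn^{1-c})$ with $c=1/578$.

\paragraph{Query Algorithm}
Given terminals $u$ and $v$, query all oracles of all components that contain both, and return the smallest answer, or $\infty$ if there is none. This takes time $\log^{O(1)}n$.

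By~\eqref{eq:cut}, the four oracles of a path together yield $\min_{x\in X}(d_K(u,x)+d_K(x,v))$. This value is never below the distance between $u$ and $v$. For the other direction, take a shortest $u$--$v$ path and the deepest component $K$ that contains all of it. The path meets one of the three separator paths of $K$. By Lemma~\ref{lem:portals}, the value obtained for that separator path is the exact distance.
\end{proof}

\subsection{From Terminals to All Nodes}

As in~\cite{KKS11}, we store an oracle only for the boundary nodes of an $r$--division and reach these nodes by a local search.

\begin{proof}[Proof of Theorem~\ref{thm:index}]
Let $a\geq1$ be a constant such that the structure of Theorem~\ref{thm:terminals} takes $O(k^cN^{1-c}\log^aN)$ bits on graphs with at most $N$ nodes. Put $N=4Wn$ and $r=(tW\log^aN)^{2/c}$. If $r\geq n$, Dijkstra's algorithm meets the time bound without any index. Assume therefore that $r<n$; in particular, $W<n$.

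\paragraph{Preprocessing Algorithm}
Choose a set $Z$ of $O(n/\sqrt r)$ nodes such that each component of $G-Z$ is incident to $O(r)$ edges. Replace each edge of weight $w$ by a path of $w$ unit edges. The resulting graph has at most $N$ nodes. Apply Theorem~\ref{thm:terminals} to it, with terminal set $Z$. The index consists of this oracle and the sorted list of the names of the nodes in $Z$. It takes $O(Wn\,r^{-c/2}\log^aN)=O(n/t)$ bits.

\paragraph{Query Algorithm}
Run Dijkstra's algorithm in $G$ from $u$, but never scan the adjacency list of a node of $Z$. The search touches $O(r)$ edges. Let $\ell_u(y)$ be the length it finds for a node $y$, or $\infty$ if it does not reach $y$. Compute $\ell_v$ in the same way. Return the minimum of $\ell_u(v)$ and of
\[
\ell_u(y)+d_G(y,y')+\ell_v(y')
\]
over all $y,y'\in Z$ reached by the two searches. This takes $O(r^2)$ queries to the terminal oracle, and time $(tW\log n)^{O(1)}$ in total.

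Every finite candidate is the length of a $u$--$v$ walk. If a shortest $u$--$v$ path avoids $Z$, then $\ell_u(v)$ is exact. Otherwise its first and last nodes in $Z$ give an exact candidate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:succinct}]
Store the graph by Lemma~\ref{lem:encoding}. Add the index of Theorem~\ref{thm:index} for $W=1$ and $t=\log n$, built with the node names of that encoding.
\end{proof}

\subsection{A Lower Bound for the Index}

The usual encoding argument for indexes (compare~\cite{GM07,Gol07}) shows that the query time in Theorem~\ref{thm:index} must be at least linear in $t$.

\begin{proposition}\label{prop:lower}
Suppose that, for every unweighted planar graph on $n$ nodes, an index of $s$ bits lets a deterministic algorithm answer each distance query by reading at most $q$ adjacency lists, where $1\leq q\leq n/6$. Then $s=\Omega(n/q)$.
\end{proposition}
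\begin{proof}
A {\em cell} is a path on three nodes. It encodes one bit by the presence or absence of an edge between its ends. Join $2q$ cells end to end by single edges to form a {\em chain}. Take $M=\lfloor n/(6q)\rfloor$ disjoint chains, and pad with isolated nodes. Each adjacency list depends on at most one bit. The distance between the ends of a chain determines the sum of its bits.

Query the ends of every chain. These queries read at most $qM$ of the $2qM$ bits, so at least $\lceil M/2\rceil$ chains have an unread bit. Encode the input by the index, followed by the bits read, in order of first reading, and then by the unread bits. Omit the last unread bit in each of the first $\lceil M/2\rceil$ chains that have one. A decoder can replay the queries and recover the omitted bits from the sums. Hence $s+2qM-\lceil M/2\rceil\geq2qM$.
\end{proof}

\section{Min-Sum Oracle}
\label{sec:minsum}

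It remains to prove Theorem~\ref{thm:minsum}.

\subsection{Overview}

We describe the profiles of $U$ as in Section~\ref{sec:description}. On a linked segment, minimizing $p_\alpha+p'_v$ is the same problem as minimizing $p_\beta+p'_v$. A query can therefore follow links, provided it knows which segments may contain the minimum. We give each record search trees that narrow the choice to three segments. The size of such a tree is proportional to the number of segments, however many portals they contain.

\subsection{Locators}

\begin{lemma}\label{lem:locator}
Let $(H';x'_1,\dots,x'_b)$ be a facial instance with profiles $p'$. Let $J\subseteq[b]$ be an interval that is partitioned into consecutive intervals $J_1,\dots,J_s$, and let $f:J\to\mathbb Z$. There is a binary search tree, called a {\em locator}, with $O(s)$ nodes and depth $O(\log s)$, such that:
\begin{itemize}
\item Each tree node stores $O(1)$ indices and values of $f$, and at most two nodes of $H'$, called {\em witnesses}.
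\item A search for $v\in V(H')$ follows one root-to-leaf path. At each tree node it uses $O(1)$ operations of Lemma~\ref{lem:access} on $v$ and the witnesses.
\item The search reports $O(\log s)$ indices with their values of $f$, and at most three of the intervals $J_1,\dots,J_s$. The minimum of $f+p'_v$ on $J$ is attained at a reported index or in a reported interval.
\end{itemize}
\end{lemma}
\begin{proof}
For $s\leq3$ we report all intervals, so let $s\geq4$.

\paragraph{A coloring of a disk}
Draw $H'$ inside a disk, with the portals on its outer face. Place a cycle of new nodes $c_1,\dots,c_s$ on the boundary of the disk, and join $c_a$ to $x'_i$ for each $i\in J_a$. The order of the portals allows this without crossings. Triangulate the disk. The new edges serve only the topological argument; distances and shortest paths always refer to $H'$.

For $y\in V(H')$, let $i(y)$ be the smallest index that minimizes $f+p'_y$ on $J$. Give $y$ the color $a$ with $i(y)\in J_a$, and give $c_a$ the color $a$. Suppose that $z$ lies on a shortest path from $y$ to $x'_{i(y)}$. For every $i\in J$,
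\[
f(i)+p'_z(i)\;\geq\;f(i)+p'_y(i)-d_{H'}(y,z)\;\geq\;f(i(y))+p'_z(i(y)),
\]
and the second inequality is strict if $i<i(y)$. Hence $i(z)=i(y)$. It follows that every color class is connected.

\paragraph{The chords triangulate a polygon}
Call a pair $\{a,a'\}$ of distinct colors a {\em chord} if some edge has ends of these two colors. We regard chords as sides and diagonals of a convex polygon with corners $1,\dots,s$. All sides are chords. No two chords cross, since they would give disjoint paths in the disk between alternating boundary nodes.

We show that every diagonal $\{a,a'\}$ that is not a chord is crossed by a chord. Consider the edges with exactly one end of color $a$. Every triangle has zero or two of them. The boundary of the disk has exactly two, namely the boundary edges at $c_a$. Hence a strip of triangles leads from one of these boundary edges to the other, crossing only such edges. The ends of the crossed edges that do not have color $a$ form a walk from $c_{a-1}$ to $c_{a+1}$, with indices taken cyclically. Every node of this walk has a neighbor of color $a$, so none has color $a'$. The walk starts and ends with colors on opposite sides of $\{a,a'\}$. One of its edges therefore gives a chord that crosses $\{a,a'\}$.

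Thus the chords form a triangulation of the polygon. Its dual tree has maximum degree at most three, so some diagonal leaves at most three quarters of the triangles on each side. We make this diagonal the root of the locator and recurse on the two subpolygons. The leaves are single triangles. For each diagonal $\{a,a'\}$, fix an edge with ends of colors $a$ and $a'$. Those of its ends that belong to $H'$ are the witnesses. We store the endpoints of $J_a$ and $J_{a'}$, and for each witness $y$ we store $i(y)$ and $f(i(y))$.

\paragraph{The search}
At the diagonal $\{a,a'\}$, report $i(y)$ for each witness $y$, and compute
\[
A_y=\bigl\{i:\ p'_v(i)-p'_y(i)<p'_v(i(y))-p'_y(i(y))\bigr\}.
\]
Let $A$ be the set of indices of $J\setminus(J_a\cup J_{a'})$ that belong to $A_y$ for every witness $y$. It is a union of $O(1)$ intervals.

We claim that all intervals $J_e$ that meet $A$ lie on the same side of the diagonal. Take the edge fixed for $\{a,a'\}$. Extend it at each witness $y$ by a shortest path to $x'_{i(y)}$, and then by the edge to the boundary node of the same color. This gives a path $\Gamma$ from $c_a$ to $c_{a'}$ that contains no other boundary node. Suppose that $i\in A\cap J_e$ and $i'\in A\cap J_{e'}$, with $e$ and $e'$ on opposite sides. Go from $c_e$ to $x'_i$, by shortest paths to $v$ and on to $x'_{i'}$, and then to $c_{e'}$. This walk must meet $\Gamma$, and it can do so only at a node of $H'$. So one of the two shortest paths from $v$, say the one to $x'_i$, meets a shortest path from a witness $y$ to $x'_{i(y)}$. By Lemma~\ref{lem:monge}(a), $i\notin A_y$, a contradiction.

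The search moves to the subpolygon on the side of $A$, or to either subpolygon if $A$ is empty. At a leaf it reports the intervals of the three corners.

\paragraph{Correctness}
Let $i^*$ minimize $f+p'_v$ on $J$, say $i^*\in J_e$, and suppose that no reported index is a minimizer. For every witness $y$ on the search path,
\[
f(i^*)+p'_v(i^*)<f(i(y))+p'_v(i(y))
\qquad\text{and}\qquad
f(i^*)+p'_y(i^*)\geq f(i(y))+p'_y(i(y)).
\]
Subtracting gives $i^*\in A_y$. We show that $e$ remains a corner of the current polygon at each diagonal $\{a,a'\}$. If $e\in\{a,a'\}$, then $e$ is a corner of both subpolygons. Otherwise $i^*\in A$, and the search moves to the side of $e$. Hence $J_e$ is reported at the leaf.
\end{proof}

\subsection{Preprocessing Algorithm}

Call an interval {\em dyadic} if it arises from $[b]$ by repeated halving, with a fixed rule for rounding. Two dyadic intervals are nested or disjoint, and every interval is a disjoint union of $O(\log m)$ dyadic ones.

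\begin{tabbing}
\qquad\=\qquad\=\kill
{\bf preprocess} $(H,U,H',U',t)$\\
{\em (i) First instance}\\
\>compute a description $\mathcal D$ that covers $U$ in $H$, with parameter $t^{17}$ (Proposition~\ref{prop:description})\\
\>split each segment into $O(\log m)$ dyadic segments of the same kind\\
\>store $\mathcal D$ with the values of its explicit segments and the constants of its links\\
{\em (ii) Locators}\\\>{\sc For Each} record $\alpha$ of $\mathcal D$ and each dyadic $J$ that contains at least two segments of $\alpha$\\
\>\>build a locator in $H'$ for $f=p_\alpha$ and the segments of $\alpha$ in $J$ (Lemma~\ref{lem:locator})\\
{\em (iii) Second instance}\\
\>let $Y$ be the set of all witnesses\\
\>compute a description that covers $U'\cup Y$ in $H'$, with parameter $t$, and store it as in Lemma~\ref{lem:access}
\end{tabbing}

The locators are kept in a table sorted by $(\alpha,J)$. The description of step (iii) receives no locators, so it creates no further witnesses.

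\begin{claim}\label{claim:space}
The data structure has size $\lgO(m/t+(k+b)t^{288})$.
\end{claim}
\begin{proof}
After the splitting, $\mathcal D$ has $S=\lgO(m/t^{17}+(k+b)t^{272})$ segments. Each segment lies in $O(\log m)$ dyadic intervals. Hence the locators have total size $\lgO(S)$, and $\abs Y=\lgO(S)$. The description of step (iii) has size
\[
O\bigl(m/t+(k+\abs Y+b)\,t^{16}\bigr)=\lgO\bigl(m/t+(k+b)\,t^{288}\bigr).\qedhere
\]
\end{proof}

\subsection{Query Algorithm}

Fix $v\in U'$. The following procedure takes a record $\alpha$ of $\mathcal D$ and a dyadic interval $J$ all of whose indices $\alpha$ resolves. To answer a query $(u,v)$, we call it with $\recstart(u)$ and $J=[b]$.

\begin{tabbing}
\qquad\=\qquad\=\kill
{\bf minsum} $(\alpha,J)$\\
{\sc If} $J$ is contained in one segment of $\alpha$\\
\>{\sc If} the segment is explicit, so that $J=\{i\}$, return $p_\alpha(i)+p'_v(i)$\\
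\>{\sc If} it is linked to $\beta$, with $p_\alpha-p_\beta=\gamma$ on it, return $\gamma+{}${\bf minsum}$(\beta,J)$\\
{\sc Else}\\
\>search for $v$ in the locator of $(\alpha,J)$\\
\>return the smallest of the following values:\\
\>\>$p_\alpha(i)+p'_v(i)$ for each reported index $i$\\
\>\>{\bf minsum}$(\alpha,J')$ for each reported segment $J'$
\end{tabbing}

\begin{claim}\label{claim:query}
The procedure returns $\min_{i\in J}(p_\alpha(i)+p'_v(i))$ in time $\log^{O(1)}m$.
\end{claim}
\begin{proof}
Since $\alpha$ resolves $J$, no blank segment meets $J$, and the same precondition holds in every recursive call. All segments are dyadic. So $J$ either lies in one segment or is a union of at least two, and in the second case its locator exists. Correctness follows from Lemma~\ref{lem:locator} by induction along the links.

A locator search takes time $\log^{O(1)}m$ by Lemma~\ref{lem:access}, because step (iii) covers $v$ and all witnesses. The search causes at most three calls, and each of these stops or follows a link. The depth of $\mathcal D$ is $O(\log\log m)$ for every $t\geq2$. The total number of calls is therefore $3^{O(\log\log m)}=\log^{O(1)}m$.
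\end{proof}

Claims~\ref{claim:space} and~\ref{claim:query} prove Theorem~\ref{thm:minsum}.

\section{Conclusion}

For undirected planar graphs with unit or moderate integer weights, exact distances in polylogarithmic time cost only $o(n)$ bits beyond the graph itself. In this setting, approximation is not needed to make a fast oracle small, although the approximate oracles of~\cite{Som11,LW21} remain much faster than ours.

Three questions are left open. The first is whether Theorem~\ref{thm:terminals} holds with $c=1/2$, which would match the compression bound of~\cite{AGMW18}. The second is how small the query time of an $O(n)$--bit oracle can be. The third concerns large weights and digraphs. For these, Lemma~\ref{lem:monge}(c) gives no useful bound, and we do not improve on the query time of~\cite{MS12,Nus11} in linear space.

\end{document}
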